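# Thompson's question on the regular inverse Galois problem for simple groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime power $q$, all but finitely many finite simple groups of Lie type over $\mathbb F_q$ are Galois groups of regular extensions of $\mathbb Q(t)$. This answers a question of Thompson for the simple groups. We also show that $\mathrm{Sp}_{2n}(p)$ is such a Galois group for every prime $p$ once $n$ exceeds an absolute constant.

## 1. Introduction

Call a finite group *regular* if it is the Galois group of an extension of $\mathbb Q(t)$ in which $\mathbb Q$ is algebraically closed. A regular group is a Galois group over every number field, and its quotients are regular. Thompson asked whether, for a given finite field $\mathbb F_q$, almost all finite groups of Lie type over $\mathbb F_q$ are regular (see the introduction of [DR23]).

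**Previous results.**

* Völklein [V], Thompson–Völklein [TV] and Dettweiler–Reiter [DR99, DR00] treated particular families, mainly for odd $q$. These include general linear, projective symplectic and some orthogonal groups; see [MM, III.10].
* Dettweiler and Reiter [DR23] proved that $\mathrm{SL}_n(q)$ is regular if $q>3$ is odd and $n>8\varphi(q-1)+11$.
* Nesterov [N] realized over $\mathbb Q$ explicit series of groups $\mathrm{PSL}_n(q)$ and $\mathrm{PSU}_n(q)$, with $n$ even and subject to congruence conditions.
* For primes $p\ge5$ and $n\ge5$, Zywina [Z] proved that $\mathrm P\Omega_n^\epsilon(p)$ is regular if $n$ is odd, or the discriminant is a square, or one of $2,3,5,7$ is a non-residue modulo $p$.
* Automorphic methods give groups of symplectic type over $\mathbb Q$ for unspecified field degrees [KLS], or for a positive density of primes [ADSW].

**New results.**

**Theorem A.** *There is an absolute constant $C$ such that, for every prime power $q$ and every $n\ge Cq$, the following groups are regular:*
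$$\mathrm{SL}_n(q),\qquad \mathrm{SU}_n(q),\qquad \Omega_n(q)\ \ (nq\text{ odd}),\qquad \mathrm{Sp}_n(q),\ \Omega^+_n(q),\ \Omega^-_n(q)\ \ (n\text{ even}).$$

Only finitely many simple groups of Lie type over $\mathbb F_q$ are not quotients of these groups. Hence:

**Corollary B.** *For every prime power $q$, all but finitely many finite simple groups of Lie type over $\mathbb F_q$ are regular.*

Over prime fields we also obtain bounds independent of the field.

**Theorem C.** *There is an absolute constant $C$ such that, for every $n\ge C$, the following groups are regular:*

* *$\mathrm{Sp}_n(p)$ for even $n$ and every prime $p$;*
* *$\mathrm{SL}_n(p)$ for every prime $p\not\equiv-1\pmod{12}$;*
* *$\mathrm{SU}_n(p)$ for every prime $p\not\equiv1\pmod{12}$.*

Theorem A goes beyond the results listed above by covering unitary groups in every large dimension, both orthogonal types over every field, and all families in characteristic 2. We do not compute $C$, so the explicit bounds in earlier work remain of interest. We make no claim about spin groups. The proof uses the classification of finite simple groups through [GS].

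**Method.** Esterle [E], following Brunat, Magaard and Marin [BMM], determines the images of Artin groups in finite Hecke algebras in three steps. He restricts to a parabolic subgroup to find a large known subgroup. He then applies a theorem of Guralnick and Saxl. Finally he identifies the field and the form by comparing the representation with its dual and its Galois twists. We apply this scheme to braid group actions on twisted cohomology that are defined over $\mathbb Q$.

We must also control the arithmetic determinant, spinor norm and Dickson invariant, as well as the type of the quadratic form. For odd $q$ we use quadratic twists, as Hall [H] and Zywina [Z] do, and work in weight two, as in [DR23]. For even $q$ we replace the quadratic character by hypergeometric systems over $\mathbb F_2$.

## 2. Conventions

Let $q$ be a power of $p$. Fix one of the four cases: linear, unitary, symplectic or orthogonal. Put $k=\mathbb F_{q^2}$ in the unitary case and $k=\mathbb F_q$ otherwise. For a $k$-space $V$ with a form of the given kind (no form in the linear case), let $I(V)$ be the isometry group. Its derived group $\Omega(V)$ is the group to be realized. All implied constants are absolute.

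The *drop* of a matrix $g$ is $\operatorname{rank}(g-1)$. A *pseudo-reflection* has drop 1, and a *transvection* is a unipotent pseudo-reflection.

A *system* $F$ is a lisse sheaf of $k$-spaces on a dense open subset of $\mathbb P^1_{\mathbb Q}$. We use the same letter for a fibre. Its *singular points* are the complex points with nontrivial local monodromy. We write $\Delta_F$ for the sum of the drops at the finite singular points. We call $F$ *irreducible* if its geometric monodromy is nontrivial and absolutely irreducible.

Put $W(E)=H^1(\mathbb P^1_{\overline{\mathbb Q}},j_*E)$. We use the following standard facts.

* $W(E)$ is the image of $H^1_c$ in $H^1$. It consists of the classes whose restrictions to all local monodromy groups vanish.
* It is lisse in families in which the punctures do not collide.
* Poincaré duality gives $W(E)^\vee\cong W(E^\vee)(1)$.
* For irreducible $E$, its dimension is the sum of all drops, including the one at $\infty$, minus $2\operatorname{rank}E$.

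To prove a group regular, it suffices to find a lisse sheaf on a $\mathbb Q$-rational variety whose arithmetic and geometric monodromy groups both equal it. One then restricts to a general rational line.

## 3. Convolution

### 3.1. Block matrices

Let $\Phi=\Phi_1\oplus\dots\oplus\Phi_a$, with projections $e_i$. Let $M\in\operatorname{End}\Phi$ have all $1+M_{ii}$ invertible. Write $M=P-R$, with $P$ block lower triangular and $R$ block upper unitriangular. Then
$$(1+e_1M)\cdots(1+e_aM)=h:=R^{-1}P.\tag{1}$$
Indeed, if the product sends $x$ to $y$, then $y_i=x_i+\sum_{l\le i}M_{il}x_l+\sum_{l>i}M_{il}y_l$, which says $Ry=Px$.

Let $V(M)$ be $\Phi/\ker M$ with the operators $1+e_iM$. Multiplication by $M$ identifies it with $\operatorname{Im}M$, with the operators $1+Me_i$. Call $M$ *simple* if $M\ne0$ and, over $\bar k$, the only $M$-stable graded subspaces are $0$ and $\Phi$.

**Lemma 1.** *Let $M$ be simple.*

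1. *Every nonzero subspace stable under all $1+Me_i$ contains $\operatorname{Im}M$, and no nonzero vector is fixed by all of them. In particular, $V(M)$ is absolutely irreducible.*
2. *On $V(M)$, the $i$-th generator has drop $\dim\Phi_i$. Its eigenvalues are those of $1+M_{ii}$, together with 1's.*
3. *(Branching.) Under the generators indexed by a subset $J$, the nontrivial composition factors of $V(M)$ are those of $V(M_J)$, where $M_J$ is the principal submatrix.*

*Proof.* Let $Z\neq0$ be stable and put $Y=\bigoplus e_iZ$. Then $MY\subset Z\subset Y$, so $Y=\Phi$ and $Z\supset\operatorname{Im}M$. If $Z$ were fixed pointwise, we would have $MY=0$, which is impossible.

Taking $Z=\operatorname{Im}M$ shows that $e_i(\operatorname{Im}M)=\Phi_i$. Also $\ker M\cap\Phi_i=0$, because this subspace is graded and stable. This proves (2).

For (3), the operators $1+e_iM$ with $i\in J$ act trivially on $\ker M$, on $\ker M_J$, and on $\Phi/\bigoplus_{i\in J}\Phi_i$. ∎

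Let $F$ be an irreducible system. Let $A_1,\dots,A_a$ be its monodromies along standard loops around its finite singular points $s_1,\dots,s_a$. Put $A_\infty=A_1\cdots A_a$, the inverse of the local monodromy at infinity. Define
$$\Phi_i=\operatorname{Im}(A_i-1),\qquad u:F\to\Phi,\ x\mapsto((A_i-1)x)_i,\qquad v:\Phi\to F,\ (x_i)\mapsto\textstyle\sum x_i,$$
and put $M=uv$. Then $u$ is injective and $v$ is surjective.

The matrix $M$ is simple. Indeed, if $Y\ne0$ is graded and stable, then $vY$ is a nonzero submodule, so $vY=F$ and $Y_i\supset(A_i-1)F$.

By (1), $vh=A_\infty v$. Since $h-1=(R^{-1}u)v$, we get $v(R^{-1}u)=A_\infty-1$. Therefore, for $l\ge0$,
$$\operatorname{rank}(h-1)^{l+1}=\operatorname{rank}(A_\infty-1)^l,\qquad \det(X-h)=(X-1)^{\Delta_F-\operatorname{rank}F}\det(X-A_\infty).\tag{2}$$

### 3.2. The monodromy of a convolution

Let $K$ be a second irreducible system, with finite singular points $t_1,\dots,t_b$, monodromies $B_j$, and associated data $\Psi=\bigoplus\Psi_j$, $u'$, $M'=P'-R'$, $h'$.

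The next formula is a twisted form of the Thom–Sebastiani–Gabrielov formula. For a Kummer sheaf $K$ it gives the matrices of [DR00] for Katz's middle convolution [K].

**Proposition 2.** *Suppose that the differences $s_i-t_j$ are distinct and that some $B_{j_0}$ has drop 1. For $z$ not among these differences put $V_z=W(F(x)\otimes K(x-z))$, and assume $\dim V_z>1$. Then, for suitable standard loops,*
$$\mathbf M=P\otimes P'-R\otimes R'$$
*is simple for the grading of $\Phi\otimes\Psi$ by pairs $(i,j)$. The geometric monodromy representation of $V$ is $V(\mathbf M)$, the generator $(i,j)$ being a loop around $s_i-t_j$.*

*Proof. Simplicity.* The principal submatrix for a fixed $i$ is $A_i\otimes P'-1\otimes R'$ on $\Phi_i\otimes\Psi$. Triangularizing $A_i$ filters it with quotients $\lambda P'-R'$, where $\lambda\ne0$. These have the same stable graded subspaces as $M'$. So every graded composition factor has a nonzero $j_0$-component.

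Let $Y\ne0$ be graded and $\mathbf M$-stable. By what we just showed, $Y$ meets $\Phi\otimes\Psi_{j_0}$ nontrivially. The principal submatrix on this space has the form $\lambda P-R$, so $Y$ contains $\Phi\otimes\Psi_{j_0}$. For each $i$, the quotient of $\Phi_i\otimes\Psi$ by its intersection with $Y$ now has zero $j_0$-component, and hence is zero. Thus $Y=\Phi\otimes\Psi$. The embedding below shows that this space has dimension greater than 1, so also $\mathbf M\ne0$.

*The braids.* Labelled configurations with distinct differences form a connected space. We may therefore move the points, carrying the local systems along. Place the $s_i$ on the imaginary axis from top to bottom, and the $t_j$ on it from bottom to top.

Take $z=1$ as base value, and a base point high up in the strip $0<\operatorname{Re}x<1$. Loops $\alpha_1,\dots,\alpha_a,\beta_1,\dots,\beta_b$ running down the strip and around the points $s_i$ and $t_j+1$ are standard generators, in this order. They act by $A_i\otimes1$ and $1\otimes B_j$.

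Straight paths from $1$ to the points $s_i-t_j$ give generators of the fundamental group of the $z$-line. The generator $(i,j)$ induces the full twist $\tau$ about the segment from $s_i$ to $t_j+1$. Put $\kappa=\alpha_i\beta_j\alpha_i^{-1}\beta_j^{-1}$. Artin's formulas read
$$\tau(\alpha_i)=\alpha_i\kappa^{-1},\qquad\tau(\beta_j)=\kappa\beta_j,\qquad\tau(\gamma)=\kappa\gamma\kappa^{-1}$$
for the generators $\gamma$ strictly between $\alpha_i$ and $\beta_j$. The remaining generators are fixed.

*The cocycles.* A cocycle $c$ representing a class of $V_1$ has $c(\alpha_i)\in\Phi_i\otimes K$ and $c(\beta_j)\in F\otimes\Psi_j$. Define $\xi(c)\in\Phi\otimes\Psi$ by
$$\xi_{ij}=(A_i-1)c(\beta_j)-(B_j-1)c(\alpha_i).$$
We have $(uF\otimes\Psi)\cap(\Phi\otimes u'K)=uF\otimes u'K$. So the kernel of $\xi$ consists of the coboundaries, and $\xi$ embeds $V_1$ in $\Phi\otimes\Psi$.

The element $\kappa$ acts trivially on $F\otimes K$, and $c(\kappa)=\xi_{ij}$. Hence $\delta=c\circ\tau-c$ satisfies
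$$\delta(\alpha_{i'})=-P_{i'i}\,\xi_{ij},\qquad\delta(\beta_{j'})=R'_{j'j}\,\xi_{ij}.$$
It follows that $\xi(\delta)=(M\otimes R'+P\otimes M')\xi_{ij}=\mathbf M\xi_{ij}$. Thus $\tau$ acts by $1+\mathbf Me_{ij}$.

By Lemma 1, $V_1$ contains $\operatorname{Im}\mathbf M$, and the action on the quotient is trivial. The same argument applied to $F^\vee$ and $K^\vee$ shows that $V_1^\vee$ has no nonzero fixed vector. So the quotient is zero. ∎

In particular, the generator $(i,j)$ has drop $\dim\Phi_i\dim\Psi_j$. Apart from 1's, its eigenvalues are those of $A_i\otimes B_j$ on $\Phi_i\otimes\Psi_j$.

### 3.3. Forms

Suppose the $A_i$ preserve a nondegenerate bilinear form with $\langle y,x\rangle=\varepsilon\langle x,y\rangle$. The *Wall form* of $A_i$ is the nondegenerate bilinear form on $\Phi_i$ defined by $\theta_i((A_i-1)x,y)=\langle x,y\rangle$.

Put $\Theta=\bigoplus\theta_i$ and $\Lambda(x,y)=\Theta(Rx,y)$. Then
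$$\Theta(Mx,y)=\langle vx,vy\rangle,\qquad\Lambda(hx,y)=\Theta(Px,y)=-\varepsilon\Lambda(y,x).\tag{3}$$
The only part that is not immediate from the definitions is the last equality on a diagonal block. There, for $x=(A_i-1)x'$ and $y=(A_i-1)y'$,
$$\theta_i(A_ix,y)=\langle A_ix',(A_i-1)y'\rangle=-\langle x,y'\rangle=-\varepsilon\theta_i(y,x).$$
Applying (3) twice shows that $h$ preserves $\Lambda$.

Suppose that $K$ has such a form too, with $\varepsilon\varepsilon'=-1$ in $k$. Define
$$Q(x)=(\Lambda\otimes\Lambda')(x,x)\qquad(x\in\Phi\otimes\Psi).\tag{4}$$
By (3), its polar form is $-(\Theta\otimes\Theta')(\mathbf Mx,y)$, whose radical is $\ker\mathbf M$. Every $1+e_{ij}\mathbf M$ preserves $Q$. Indeed, for $y=e_{ij}\mathbf Mx$, both $Q(y)$ and $(\Theta\otimes\Theta')(\mathbf Mx,y)$ equal $(\Theta\otimes\Theta')(y,y)$.

We also use two facts about orthogonal groups of large dimension [T, Ch. 11].

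* For odd $q$, the class of $g$ in $\mathrm O(V)/\Omega(V)\cong(\mathbb Z/2)^2$ is given by the parity of its drop and the square class of the determinant of its Wall form.
* In characteristic 2, the parity of the drop is a homomorphism, the Dickson invariant. Its kernel is $\Omega(V)$.

## 4. Recognizing the group

**Theorem (Guralnick–Saxl [GS, §7]; see also [E]).** *Let $G\le\mathrm{GL}_n(\overline{\mathbb F}_p)$ be finite, irreducible, primitive and tensor-indecomposable, with $n>10$. Suppose $G$ has a nontrivial element of drop at most $\max(2,\sqrt n/2)$. Then one of the following holds.*

* *$G$ is classical in its natural representation: it has a normal subgroup conjugate to some $\mathrm{SL}_n(q_0)$, $\mathrm{SU}_n(q_0)$, $\mathrm{Sp}_n(q_0)$ or $\Omega_n^\epsilon(q_0)$.*
* *Up to scalars, $G$ is an alternating or symmetric group of degree $n+1$ or $n+2$ on its deleted permutation module.*

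Consider pairs $(\sigma,\pm1)$ with $\sigma\in\operatorname{Aut}\bar k$. For a group $G$ acting on $V$, let $\Sigma(G)$ be the set of pairs with $V^\sigma\cong V^{\pm1}$ over $\bar k$, where $V^{-1}$ means the dual. For a matrix $g$, let $\Sigma(g)$ be the set of pairs for which $\lambda\mapsto\sigma(\lambda)^{\pm1}$ preserves the multiset of eigenvalues.

In large dimension, $\Sigma_0:=\Sigma(\Omega(V))=\Sigma(I(V))$ consists of the following pairs.

* Linear case: $(\sigma,1)$ with $\sigma$ trivial on $\mathbb F_q$.
* Symplectic and orthogonal cases: $(\sigma,\pm1)$ with $\sigma$ trivial on $\mathbb F_q$.
* Unitary case: $(\sigma,1)$ with $\sigma$ trivial on $\mathbb F_{q^2}$, and $(\sigma,-1)$ with $\sigma$ inducing $x\mapsto x^q$ on $\mathbb F_{q^2}$.

**Proposition 3.** *Let $n=\dim V$ exceed a suitable absolute constant, and let $G\le I(V)$ be absolutely irreducible. Assume:*

1. *$G$ is generated by elements of drop at most 12.*
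2. *Some subgroup has a composition factor over $\bar k$, of dimension at least $n/10$, on which it induces a group $D$ generated by pseudo-reflections of order greater than 2.*
3. *Some $g\in G$ has $\Sigma(g)=\Sigma_0$.*

*Then $G\supset\Omega(V)$, unless $p=2$, $V$ is symplectic, and $G$ preserves a nondegenerate quadratic form over $\bar k$.*

*Proof.* If $g_1$ is not scalar, then $g_1\otimes g_2$ has drop at least the size of $g_2$, as one sees by triangularizing $g_2$. So an irreducible group generated by elements of drop less than the square root of the dimension is tensor-indecomposable. This applies to both $G$ and $D$.

A pseudo-reflection that moves a block of imprimitivity interchanges two lines and has order 2. Hence $D$ is primitive. In the second case of the Guralnick–Saxl theorem all pseudo-reflections have order 2, so $D$ is classical.

Thus $G$ has a simple section $S$ that involves the unitriangular group of degree $\lfloor n/20\rfloor-1$ over $\mathbb F_p$. For large $n$ we have $|S|>(n+2)!$, and the Sylow $p$-subgroups of $S$ have class greater than 12.

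Suppose $G$ is imprimitive. Some generator moves a block, so the blocks have dimension at most 12. The $p$-subgroups of the kernel of the action on blocks then have class less than 12, and the quotient embeds in $S_n$. Neither can involve $S$, a contradiction. The order of $S$ also excludes the alternating and symmetric case. So $G$ has a normal classical subgroup $N$.

If $V^\sigma\cong V^{\pm1}$ as $N$-modules, then as $G$-modules they differ by a character. That character is trivial, because each generator has eigenvalue 1 with multiplicity greater than $n/2$. Thus
$$\Sigma_0\subset\Sigma(G)=\Sigma(N)\subset\Sigma(g)=\Sigma_0.$$
So $q_0=q$, and $N$ is linear, unitary or self-dual according as $\Omega(V)$ is. Since $N$ is perfect, $N\le\Omega(V)$.

For odd $p$, the invariant bilinear form distinguishes symplectic from orthogonal groups. Neither of $|\Omega_n^\pm(q)|$ divides the other, and both are less than $|\mathrm{Sp}_n(q)|$. So $N=\Omega(V)$, unless $p=2$, $V$ is symplectic and $N$ is orthogonal. In that case $N$ preserves a unique quadratic form with the given polar form, and therefore so does $G$. ∎

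## 5. The input systems

### 5.1. Solvable monodromy

For $m\ge3$ there is a regular $\mathbb Z/m$-cover of $\mathbb P^1_{\mathbb Q}$ branched exactly at the primitive $m$-th roots of unity, and totally ramified there [MM, I.5.1]. We need the usual construction of split extensions with abelian kernel, with control of the ramification.

**Lemma 4.** *Fix a regular $H$-cover $\mathcal C\to\mathbb P^1_{\mathbb Q}$. Let $A$ be a finite $H$-module generated by elements $a_i$ of orders $m_i\ge3$. Then $\mathcal C$ is dominated by a regular $A\rtimes H$-cover with the following properties.*

* *The inertia groups at the old branch points inject into $H$.*
* *The new branch points avoid any given finite set.*
* *The new branch points consist, for each $i$, of $3e\varphi(m_i)$ points with inertia group conjugate to $\langle a_i\rangle$. Here $e\geq1$ depends only on the $H$-cover.*

*Proof.* Choose a nonconstant $y\in\mathbb Q(\mathcal C)$ with distinct $H$-conjugates, and let $e$ be its degree. Two conjugates cannot differ by a constant, since $H$ is finite.

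For each $i$, pull back the cyclic cover of degree $m_i$ along $y+c$ for three rational numbers $c$. For general choices, the branch points of all these covers and all their $H$-translates are distinct. Moreover $y$ is unramified at them, and they lie over no old or forbidden point.

View these covers as characters with values in $\langle a_i\rangle$, and let $\psi$ be their sum. The corestriction of $\psi$ to the function field of $\mathbb P^1$ is represented by an $A$-valued cocycle, which defines a homomorphism to $A\rtimes H$. Its restriction to the Galois group of $\mathbb Q(\mathcal C)$ is the sum of the $H$-conjugates of $\psi$. This gives the stated inertia groups. Their conjugates generate $A$, so the homomorphism is geometrically surjective. ∎

We now define the systems $F$. Below, $\zeta\in\bar k$ has order $m$. Each $F$ is irreducible, has $\Delta_F=O(m)$, and has a finite *marked point* whose local monodromy $a$ is semisimple with $\Sigma(a)=\Sigma_0$. New branch points are always chosen finite.

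**Dihedral systems.** Let $m=q+1$. Apply Lemma 4 to $\mathrm O_2^-(q)=C_m\rtimes C_2$. As double cover take $y^2=x$ if $q$ is even, and $y^2=\prod_{i=1}^6(x-i)$ if $q$ is odd. The old branch points have reflections as local monodromy, of drop 1. The new ones have eigenvalues $\zeta^{\pm1}$. They are marked because $\mathbb F_p(\zeta+\zeta^{-1})=\mathbb F_q$.

**Dicyclic systems ($q$ odd).** Let $m=q+1$. The dicyclic subgroup of order $2m$ in $\mathrm{SL}_2(q)$ is a quotient of $C_m\rtimes C_4$. Lemma 4 gives a symplectic system of rank 2, nonsingular at $\infty$. If $q=p$, we may instead take $m=4$, since $Q_8\le\mathrm{SL}_2(p)$.

**Systems of rank 3.** In the unitary case let $m=q+1$. In the linear case with $q\ge5$ let $m=q-1$. Let $A$ be the group of diagonal matrices of determinant 1 with entries in $\langle\zeta\rangle$. With $C_3$ permuting the coordinates, $A$ is generated as a module by
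$$a=\operatorname{diag}(\zeta,\zeta,\zeta^{-2})\quad\text{and}\quad\operatorname{diag}(\zeta,\zeta^{-1},1).$$
A pair belongs to $\Sigma(a)$ exactly when $\sigma(\zeta)^{\pm1}=\zeta$. So $\Sigma(a)=\Sigma_0$. In the linear case this uses that $-1$ is not a power of $p$ modulo $q-1$ when $q\ge5$. If $q=p$, we may instead take $m\in\{3,4\}$, provided $m$ divides $p-1$ in the linear case or $p+1$ in the unitary case.

In the linear case with $q\le4$, take $m=q^2+q+1$ and $A=\langle a\rangle$, where $a=\operatorname{diag}(\zeta,\zeta^q,\zeta^{q^2})$. Inspecting the exponents modulo $7$, $13$ and $21$ gives $\Sigma(a)=\Sigma_0$. Here $A\rtimes C_3$ acts on $\mathbb F_{q^3}$ by the elements of norm 1 and the Frobenius map.

In all cases $A\rtimes C_3$ is an absolutely irreducible subgroup of $\mathrm{SL}_3(q)$ or $\mathrm{SU}_3(q)$. Let $C_2$ invert $A$ and centralize $C_3$. On monomial matrices this is the inverse-transpose automorphism.

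Apply Lemma 4 with $H=C_3\times C_2$ over the line with coordinate $w=x-1/x$. The quadratic extension is $\mathbb Q(x)$. The cubic extension is the sum of $l\in\{1,2,3\}$ general translates of the basic cubic character, and has $2l$ branch points. Over $\mathbb Q(x)$ we obtain a system $F$ of rank 3, nonsingular at $\infty$, such that
$$\det F=1,\qquad\iota^*F\cong F^\vee\quad\text{for }\iota(x)=-1/x.\tag{5}$$
Both statements hold arithmetically. The cubic extension contributes $4l$ points of drop 2, so $\Delta_F\equiv8l\pmod3$. Thus **$\Delta_F$ can be given any residue modulo 3.**

### 5.2. Hypergeometric systems

We need irreducible systems $K_0$ over $\mathbb F_p$ with a nondegenerate alternating pairing $K_0\otimes K_0\to\mathbb F_p(-1)$. They are singular at $0,1,\infty$, with local monodromies $T_0,T_1,T_\infty$. Here $T_0$ is a transvection, and the other two have the following characteristic polynomials, where $\phi_l$ is the $l$-th cyclotomic polynomial.

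| $p$ | rank $r$ | $T_1$ | $T_\infty$ |
|---|---|---|---|
| odd | 2 | $\phi_6$ | $\phi_4$ |
| 2 | 4 | $\phi_5$ | $\phi_3^2$ |
| 2 | 6 | $\phi_7$ | $\phi_3\phi_5$ |

Both $T_1$ and $T_\infty$ have drop $r$. Any such triple is absolutely irreducible. Otherwise $T_0$ would act trivially on a nonzero submodule or quotient, and the two polynomials would have a common root modulo $p$.

For odd $p$, take the first cohomology modulo $p$ of the elliptic curves
$$Y^2=X^3-3(1-x)X+2(1-x).$$
The singular fibres at $0,1,\infty$ have types $\mathrm I_1,\mathrm{II},\mathrm{III}^*$. The geometric monodromy group is irreducible and contains a transvection, so it is $\mathrm{SL}_2(p)$.

For $p=2$, let $T_1$ and $T_\infty^{-1}$ be companion matrices and put $T_0=(T_1T_\infty)^{-1}$. By Levelt's theorem, an irreducible triple with product 1, with $T_0$ of drop 1 and with the given characteristic polynomials, is unique up to conjugacy. (The proof of [BH, Theorem 3.5] works over any field.)

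Galois conjugation replaces local monodromies by conjugates of powers prime to their orders, so it preserves these data. Over $\mathbb F_2$ the resulting intertwiners are unique. They therefore extend the representation to the arithmetic fundamental group. In the same way there is a unique isomorphism $K_0\cong K_0^\vee$. The corresponding form is symmetric by uniqueness. It is alternating because $x\mapsto\langle x,x\rangle$ is an invariant linear form. Tate twists are trivial modulo 2.

**Pull-backs.** Let $g_0,g_\infty$ be coprime polynomials with rational roots, whose degrees differ by one, and let $g_0$ have a simple root. For general $c\in\mathbb Q^\times$, the map $g=cg_0/g_\infty$ is unramified over 1, and $g^{-1}(1)$ avoids any given finite set.

Put $K=g^*K_0$. Its local monodromy is $T_0^e$ at a zero of order $e$, is $T_\infty^e$ at a pole of order $e$, and is $T_1$ at the points of $g^{-1}(1)$.

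The geometric monodromy group of $K$ equals that of $K_0$. To see this, note that $g$ factors through the cover of $\mathbb P^1\setminus\{0,1,\infty\}$ defined by the image of the fundamental group. This cover is unramified over 1, hence cyclic and totally ramified over 0. As $g$ has a simple zero, the cover is trivial.

**Lemma 5.** *Let $p=2$, $r\in\{4,6\}$, $\nu\in\{1,2\}$ and $T\in\{T_0,T_\infty\}$. Every sufficiently large integer congruent to $\nu$ modulo 2 equals $\Delta_K$ for a pull-back $K$ of rank $r$ with local monodromy $T$ at $\infty$. Moreover, $K$ has exactly $\nu$ finite points of odd drop, and these are rational transvection points.*

*Proof.* Let $g_0$ have $\nu$ simple roots and otherwise double roots. Let $g_\infty$ have $e$ triple roots and otherwise simple roots. Choose the sign of $\deg g_0-\deg g_\infty$ according to $T$.

We have $T_0^2=1$. Since $T_\infty$ has one Jordan block for each eigenvalue, $T_\infty^3$ has drop $r-2$. Hence
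$$\Delta_K=\nu+r\deg g+r\deg g_\infty-2(r+1)e.$$
Raising both degrees by 2 adds $4r$. As $e$ runs from $0$ to $2r-1$, the last term runs through all even residues modulo $4r$. ∎

## 6. The arithmetic determinant

**Lemma 6.** *Let $F$ be a system of rank 3 from §5.1. Let $K$ be an irreducible system over $\mathbb F_p$ with a nondegenerate alternating pairing into $\mathbb F_p(-1)$. Suppose that $K$ has a local monodromy of drop 1 and has no singular point in common with $F$. Then the determinant of the Galois module $W(F\otimes K)(1)$ has order at most 2.*

*Proof.* Let $U\subset\mathrm{SL}_{2,\mathbb Q}$ be the complement of the irreducible divisors $\{\gamma:\gamma(t)=s\}$, where $s$ is singular for $F$ and $t$ is singular for $K$. On $U$ we have the lisse sheaf
$$V_\gamma=W(\gamma^*F\otimes K)(1).$$
Since $\mathrm{SL}_2(\mathbb C)$ is simply connected, $\pi_1(U(\mathbb C))$ is normally generated by meridians of these divisors.

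Choose a complex coordinate in which $\infty$ is nonsingular for $K$. For general $\gamma$, the line $z\mapsto\gamma\circ(x\mapsto x+z)$ meets all the divisors transversally, at distinct points. Proposition 2 applies to this line. All local monodromies of $F$ and $K$ have determinant 1, so every meridian has determinant 1 on $V$.

Hence $\det V_\gamma$ is the same Galois character $\delta$ for all $\gamma\in U(\mathbb Q)$. Now $\iota$ is represented in $\mathrm{SL}_2(\mathbb Q)$, and we can choose a rational $\gamma$ with $\gamma,\iota\gamma\in U$. By (5) and Poincaré duality, $V_{\iota\gamma}\cong V_\gamma^\vee$. So $\delta=\delta^{-1}$. Finally, $1\in U(\mathbb Q)$. ∎

## 7. Odd characteristic

### 7.1. The family

Take $F$ dicyclic in the symplectic case, dihedral in the orthogonal case, and of rank 3 otherwise. Let $K$ be a pull-back with $\deg g_0=\deg g_\infty+1$. We require $K$ to be nonsingular at the marked point of $F$, and $F$ to be nonsingular at some transvection point of $K$.

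Write $L_f$ for the quadratic character of $\sqrt{f(x)}$. Put $E=F\otimes K$. In §7.3 we also allow twists of $E$ by $L_{x-s}$, for reflection points $s$ of $F$.

The geometric monodromy group of $E$ contains $1\otimes\mathrm{SL}_2(p)$, so $E$ is irreducible. Its rank $r_E$ is 4 or 6. Its local monodromy at infinity has characteristic polynomial $(X^2+1)^{r_E/2}$. Let $S$ be its set of finite singular points.

For $d\geq|S|$, let $Z_d$ be the variety of monic squarefree polynomials of degree $d$ with no root in $S$. On $Z_d$ consider
$$V_f=W(E\otimes L_f)(1),\qquad n=\dim V_f=\Delta_E+r_E(d-1).\tag{6}$$
By Poincaré duality and the pairing on $K$, the arithmetic monodromy lies in $I(V)$. The Tate twist makes the multiplier trivial.

In each case we shall choose $E$ with $\Delta_E=O(m)$ and $\Delta_E\equiv n\pmod{r_E}$. For $n\ge Cm$, equation (6) then determines $d$, and we have $d\ge|S|$ and $d-2\ge n/10$.

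**The geometric monodromy contains $\Omega(V)$.** Restrict to a line $f=(x-z)f_0$. Proposition 2 applies to $E\otimes L_{f_0}$ and $L_x$. It gives $\mathbf M=-P-R$, where $P,R$ belong to $E\otimes L_{f_0}$. We check the hypotheses of Proposition 3.

1. The generators have drop at most 6.
2. Let $J$ be the set of roots of $f_0$. Then $\mathbf M_J$ is a sum of copies of the skew matrix of size $d-1$ with entries $2$ below the diagonal and $-2$ above it. This matrix is simple and has rank at least $d-2$. Its generators are transvections, of order $p>2$. Apply Lemma 1(3).
3. Apart from 1's, the generator at the marked point has the eigenvalues $-\lambda$, each twice, where $\lambda\ne1$ runs over the eigenvalues of $a$. So its set $\Sigma$ is $\Sigma(a)=\Sigma_0$.

**Meridians.** For $s\in S$, the generator at $s$ is a meridian of the hyperplane $f(s)=0$. A meridian of the discriminant is a half twist of two roots of $f$, both with local monodromy $-1$. On the values of a cocycle at the two loops it acts by $(c_1,c_2)\mapsto(2c_1-c_2,c_1)$. So it is unipotent and has odd order.

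**Lemma 7.** *Let $\chi$ be a homomorphism from the arithmetic monodromy group of $V$ to $(\mathbb Z/2)^l$. Suppose that the meridians at rational points $s_1,\dots,s_l\in S$ map to a basis. Then the cover of $Z_d$ defined by $\chi$ is a $\mathbb Q$-rational variety, and the geometric monodromy on it still contains $\Omega(V)$.*

*Proof.* The variety $Z_d$ is the complement of a hypersurface in affine space, so each quadratic character is given by the square root of a unit. The discriminant occurs in this unit to an even power, because its meridian has odd order.

In the dual basis, the cover therefore has equations $y_i^2=f(s_i)D_i(f)$. Here $D_i$ is a constant times a product of resultants of $f$ with minimal polynomials of points of $S\setminus\{s_1,\dots,s_l\}$.

Since $d\ge|S|$, the values $f(s_i)$ and the residues of $f$ modulo these minimal polynomials form part of an affine coordinate system. Solving the equations for the $f(s_i)$ proves rationality. The last assertion holds because the cover is abelian and $\Omega(V)$ is perfect. ∎

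### 7.2. Symplectic, linear and unitary groups

Choose $K$ with singular set disjoint from that of $F$, and with $g_0$ squarefree of degree 1 or 2. Then $\Delta_K$ is 3 or 8, so its parity is at our disposal.

In the symplectic case, $\Delta_E=2\Delta_F+2\Delta_K$ takes either even residue modulo 4. Since $I(V)=\Omega(V)$, the family (6) shows that $\mathrm{Sp}_n(q)$ is regular for all even $n\ge Cm$.

In the linear and unitary cases, $\Delta_E=2\Delta_F+3\Delta_K$ takes any residue modulo 6. The local monodromies of $E$ have determinant 1. So the meridian at $s\in S$ has determinant $(-1)^{\dim\Phi_s}$ on $V$, and $(\det V)^2$ is geometrically trivial. By Lemma 6, applied to $K\otimes L_f$, it is trivial at a rational point. Hence it is trivial.

At a root of $g_0$ the drop of $E$ is 3, so the meridian there has determinant $-1$. Lemma 7, with $\chi=\det$, shows that $\mathrm{SL}_n(q)$ and $\mathrm{SU}_n(q)$ are regular for all $n\ge Cm$.

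### 7.3. Orthogonal groups

Here $F$ has six rational reflection points. Let $g_0$ have six simple roots and two *spare* roots of multiplicity $p-1$, and let $g_\infty$ be squarefree. Place $e\in\{3,4,5,6\}$ of the simple roots at reflection points $s_1,\dots,s_e$ of $F$. Keep all other singular points of $K$ away from those of $F$.

At $s_i$ the local monodromy of $E$ is $\rho\otimes T_0$ for a reflection $\rho$. It has drop 3, whereas two separate points would contribute $2+2$. So we can choose $e$ with $\Delta_E\equiv n\pmod4$. Also $\Delta_E=O(q)$.

We compute the Wall form of $\rho\otimes T_0^l$ for $p\nmid l$. Let $x_\pm$ be eigenvectors of $\rho$ with eigenvalues $\pm1$. On $x_-\otimes K$ the operator minus 1 has determinant 4 and the form is symplectic, so this part of the Wall form has square determinant. The part coming from $x_+\otimes K$ has dimension one. Modulo squares we get
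$$\det\theta=l\,\langle x_+,x_+\rangle\,c_0,\tag{7}$$
where $c_0$ depends only on $T_0$. At a spare root, the Wall form of $1\otimes T_0^l$ is a multiple of the binary form on $F$. So the square class of its determinant does not depend on $l$.

Define a *switch at $s_i$* as follows.

* If $q\equiv1\pmod4$, twist $E$ by $L_{x-s_i}$. This interchanges $x_+$ and $x_-$. The product of their norms is a nonsquare, because the plane $F$ is anisotropic.
* If $q\equiv3\pmod4$, interchange the multiplicities in $g_0$ of $s_i$ and of an unused spare root. This changes $l$ from $1$ to the nonsquare $-1$.

By (7), a switch multiplies $\det\theta_{s_i}$ by a nonsquare. It changes neither $\Delta_E$ nor the square classes of the other Wall determinants. After at most one switch, at $s_2$, the determinants at $s_1$ and $s_2$ lie in different square classes.

On the line $f=(x-z)f_0$ we have $\dim\Phi=n$, so $V=\Phi$. By §3.3, its invariant symmetric form is, up to a scalar, $\Theta(\mathbf Mx,y)$. For this form, the Wall form of the generator $1+e_s\mathbf M$ is exactly $\theta_s$. So the meridians at $s_1$ and $s_2$, which have drop 3, form a basis of $\mathrm O(V)/\Omega(V)$. By Lemma 7, $\Omega(V)$ is regular.

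It remains to obtain both types when $n$ is even. The determinant of the form is
$$\det(-1-h)\prod_s\det\theta_s.$$
By (2), $h$ has characteristic polynomial $(X^2+1)^2(X-1)^{n-4}$. So the first factor depends only on $n$. A switch at $s_3$ therefore changes the type and preserves $n$. This proves Theorem A for odd $q$.

## 8. Characteristic 2

Take $F$ dihedral in the symplectic and orthogonal cases, and of rank 3 otherwise. Take $K$ of rank $r$ from Lemma 5, with $r=4$ except in §8.2. Rescale the variable of $K$ by a general rational number, so that the differences $s_i-t_j$ are distinct. We use the family
$$V_z=W(F(x)\otimes K(x-z)).$$
In every case below, $n=\operatorname{rank}(F)\,\Delta_K+O(m)$. So for $n\ge Cm$ the required $\Delta_K$ is large enough for Lemma 5, and $\Delta_K-r\ge n/10$.

Let $G$ be the geometric monodromy group. By Proposition 2, it is absolutely irreducible and generated by elements of drop at most 12. Let $s_i$ be the marked point of $F$, and let $t_{j_0}$ be a transvection point of $K$. The generator $(i,j_0)$ has the same eigenvalues different from 1 as $a$. So hypotheses 1 and 3 of Proposition 3 hold.

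**Hypothesis 2.** Restrict to the generators $(i,j)$ with this fixed $i$. Let $\lambda\ne1$ be an eigenvalue of $a$, and put $M_\lambda=\lambda P'-R'$. By Lemma 1, $Y=V(M_\lambda)$ is a composition factor. The kernel of $M_\lambda$ is the $\lambda^{-1}$-eigenspace of $h'$, so (2) gives $\dim Y\ge\Delta_K-r$.

Write $\gamma_j$ for the generators on $Y$, and let $\psi$ span $\Psi_{j_0}$. Then $\gamma_{j_0}(y)=y+\ell(y)\psi$ for a linear form $\ell$ with $\ell(\psi)=\lambda-1$. So $\gamma_{j_0}$ is a pseudo-reflection of odd order at least 3. For $j\ne j_0$,
$$\ell(\gamma_j\psi)=\lambda-1+\lambda M'_{j_0j}M'_{jj_0}\in\{\lambda-1,\,1\},$$
because $K$ is defined over $\mathbb F_2$. In particular this value is nonzero.

Let $D$ be the normal closure of $\gamma_{j_0}$ in the group generated by the $\gamma_j$. By Clifford's theorem, $Y$ is a sum of irreducible $D$-modules. The pseudo-reflection $\gamma_{j_0}$ acts nontrivially on exactly one summand $Y_0$. This summand is therefore an isotypic component. It contains $\psi$, and $\ell$ vanishes on the other components.

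Since $\ell(\gamma_j\psi)\ne0$, every $\gamma_j$ preserves $Y_0$. So $Y_0=Y$, and hypothesis 2 holds.

### 8.1. Linear and unitary groups

Let $K$ have local monodromy $T_\infty$ at infinity. Then
$$n=4\Delta_F+3\Delta_K-12.$$
By choosing $\Delta_F$ modulo 3 and then $\Delta_K$, we obtain every $n\ge Cm$. The arithmetic monodromy lies in $I(V)$ by duality, and $G\supset\Omega(V)$ by Proposition 3.

All generators of $G$ have determinant 1. At a rational point the determinant has order at most 2, by Lemma 6. It is therefore trivial, since $|k^\times|$ is odd. So both monodromy groups equal $\mathrm{SL}_n(q)$, respectively $\mathrm{SU}_n(q)$.

### 8.2. Orthogonal groups

The dihedral system $F$ has reflections at $0$ and $\infty$, and all its other drops equal 2. So $\Delta_F$ is odd. Reflections are unipotent in characteristic 2, so $h$ is unipotent by (2).

Let $K$ have local monodromy $T_\infty$ at infinity, and put $w=\Delta_K-r$. Then
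$$n=r\Delta_F+2w.\tag{8}$$

**Claim.** *The form $Q$ in (4) descends to $V=(\Phi\otimes\Psi)/\ker\mathbf M$, and has type $(-1)^w$ there.*

By (2), $\Psi=\Psi^0\oplus\Psi^1$, where $\Psi^0=\ker(h'-1)$ has dimension $w$ and $\Psi^1=\operatorname{Im}(h'-1)$. On $\Psi^1$, the operator $h'$ has the characteristic polynomial $\chi$ of $T_\infty$. As $h'$ preserves $\Lambda'$, the two summands are orthogonal on both sides. So $Q$ is the orthogonal sum of its restrictions to $\Phi\otimes\Psi^1$ and $\Phi\otimes\Psi^0$.

On $\Phi\otimes\Psi^1$, the isometry $h\otimes h'$ has characteristic polynomial $\chi^{\Delta_F}$, and so has no eigenvalue 1. Since $\ker\mathbf M=\ker(h\otimes h'-1)$, the form $Q$ is nondegenerate there.

Under the semisimple part of this isometry, the space is an orthogonal sum of hyperbolic pairs and nondegenerate irreducible subspaces. The latter have minus type. So the type is $(-1)^l$, where $l$ counts the self-reciprocal irreducible factors of $\chi^{\Delta_F}$ over $\mathbb F_q$ with multiplicity.

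For $\chi=\phi_3^2$ this count is even. For $q=2^f$, the polynomial $\phi_3\phi_5$ has two such factors if $4\nmid f$, and none if $4\mid f$. So $\Phi\otimes\Psi^1$ has plus type.

On $\Psi^0$, the form $\Lambda'$ is nondegenerate and, by (3), symmetric. So $\Psi^0$ is an orthogonal sum of lines of norm 1 and alternating planes. The number of lines is congruent to $w$ modulo 2.

Let $Q_F$ be the anisotropic quadratic form on $F$. Since $Q_F((A_i-1)y)=\langle y,(A_i-1)y\rangle$, the definition of $\Lambda$ gives $\Lambda(x,x)=Q_F(vx)$. So each line contributes the form $Q_F(vx)$, which descends to a plane of minus type. By (3), each alternating plane contributes
$$(x,y)\mapsto\Lambda(x,y)+\Lambda(y,x)=\langle vx,vy\rangle,$$
which descends to a hyperbolic form. This proves the claim.

Given an even $n\ge Cm$ and a type, choose the parity of $w$ according to the type. Then choose $r\in\{4,6\}$ so that (8) holds modulo 4, which is possible because $\Delta_F$ is odd. Lemma 5 provides $K$ with $\Delta_K=w+r$.

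By Proposition 3, $G\supset\Omega(V)$. The arithmetic monodromy group normalizes $G$ and, by Poincaré duality, preserves the polar form of $Q$. So it preserves $Q$, the unique $G$-invariant quadratic form with that polar form.

A generator $(i,j)$ has odd drop exactly when $s_i=0$ and $t_j$ is one of the $\nu\le2$ rational transvection points of $K$. The Dickson invariant therefore defines a cover
$$y^2=c\prod_{l=1}^{\nu}(z-z_l),\qquad c\in\mathbb Q^\times,\quad z_l\in\mathbb Q.$$
This is a conic with a rational point. On it, both monodromy groups equal $\Omega(V)$. So $\Omega_n^+(q)$ and $\Omega_n^-(q)$ are regular.

### 8.3. Symplectic groups

Use the same $F$. Let $K$ have rank 4 and local monodromy $T_0$ at infinity. The local monodromy of $F\otimes K$ at infinity has drop 4, so
$$n=4\Delta_F+2\Delta_K-12.$$
This takes every even value $n\ge Cm$.

By §3.3, $V$ has a $G$-invariant nondegenerate alternating form. It is proportional to the Poincaré pairing, so the arithmetic monodromy lies in $\mathrm{Sp}(V)$. By Proposition 3, it remains to show that $G$ preserves no nondegenerate quadratic form.

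Suppose it does. By (1), the product of the generators in lexicographic order is $\mathbf h=h\otimes h'$. The drops of the generators add up to $\dim(\Phi\otimes\Psi)$. Since $V\cong\operatorname{Im}(\mathbf h-1)$, the drop of $\mathbf h$ on $V$ is $\operatorname{rank}(\mathbf h-1)^2$.

As the Dickson invariant is a homomorphism, $\dim\ker(\mathbf h-1)^2$ is even. Equivalently, the unipotent matrix $\mathbf h$ has an even number of Jordan blocks of size 1.

Write $J_l$ for a unipotent block of size $l$. By (2),
$$h\sim J_3\oplus J_1^{\oplus(\Delta_F-3)},\qquad h'\sim J_3\oplus J_2^{\oplus2}\oplus J_1^{\oplus(\Delta_K-7)}.$$
In characteristic 2 we have $J_3\otimes J_3\sim J_1\oplus J_4\oplus J_4$ and $J_3\otimes J_2\sim J_2\oplus J_4$. So $\mathbf h$ has
$$1+(\Delta_F-3)(\Delta_K-7)$$
blocks of size 1. This number is odd because $\Delta_F$ is odd, a contradiction. Hence both monodromy groups equal $\mathrm{Sp}_n(q)$.

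## 9. Proofs of the main theorems

Sections 7 and 8 realize each group for all admissible $n\ge Cm$. The choices in §5.1 satisfy $m\le6q$, which proves Theorem A and Corollary B.

For $q=p\ge5$, §5.1 allows $m=4$ in the symplectic case. It allows $m\in\{3,4\}$ in the linear case if $p\not\equiv-1\pmod{12}$, and in the unitary case if $p\not\equiv1\pmod{12}$. With these choices, §7.2 gives an absolute bound on $n$. The primes 2 and 3 are covered by Theorem A. This proves Theorem C. ∎
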